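\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\dv}{\nabla\cdot}
\newcommand{\ini}{\mathrm{in}}

\begin{document}
\title[Magnetic inhibition in ideal MHD]{Magnetic inhibition of gravity-driven instabilities in ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniform magnetic field can suppress the Rayleigh--Taylor instability for all time in the incompressible ideal magnetohydrodynamic (MHD) equations, with no viscosity, resistivity or damping. The fluid is horizontally periodic, vertically unbounded, and arbitrarily stratified in a finite layer. If the vertical component of the field exceeds the critical value given by the energy principle, then small localized perturbations generate global smooth solutions which remain small. This holds for general two-dimensional perturbations and for frozen-in three-dimensional ones. Below the critical value the steady state is nonlinearly unstable. No decay of linear waves is assumed, and we show that such decay can fail.
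\end{abstract}

\maketitle

\section{Introduction}

In laboratory and astrophysical plasmas, the stability of a static equilibrium is usually decided by the energy principle, that is, by the sign of the second variation of the potential energy. For a stratified ideal fluid in a vertical magnetic field, Hwang \cite{H} showed that a negative direction produces nonlinear instability, and her variational formula shows that the tension of the field lines lowers the growth rate. It is natural to ask whether a field strong enough to remove all negative directions really holds the fluid in place. Without dissipation this is a question of global regularity for a quasilinear system.

Our purpose is to answer this question affirmatively, at the exact threshold predicted by the energy principle.

The incompressible ideal MHD equations are
\begin{equation}\label{mhd}
\begin{aligned}
\rho_t+V\cdot\nabla\rho&=0,\\
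\rho(V_t+V\cdot\nabla V)+\nabla P&=B\cdot\nabla B+\rho g e_1,\\
B_t+V\cdot\nabla B&=B\cdot\nabla V,\qquad \dv V=\dv B=0,
\end{aligned}
\end{equation}
for the density $\rho$, the velocity $V$, the magnetic field $B$ and the total pressure $P$. The coordinates are $(x,y,z)$ and $g>0$, so the $x$ axis points downward. The domain is $\Omega=I\times\T^2$, with $\T=\R/2\pi\mathbb Z$, in one of two cases.

\smallskip
(Case I) $I=\R$.

(Case II) $I=(-\infty,0)$. The fluid lies above a floor, on which we impose the usual vertical-field conditions $V_1=0$, $B_2=B_3=0$.
\smallskip

The steady state is $(\rho_0(x),0,B_0)$. The field $B_0=(b,B_0')$ is constant, with $b>0$ and $B_0'\in\R^2$; in Case II, $B_0'=0$. The density $\rho_0$ is any smooth, positive, nonconstant function whose derivative has compact support in $I$. We fix a compact interval $\mathcal K\subset I$ containing this support in its interior.

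\begin{notation}
We write $D_t=\partial_t+V\cdot\nabla$, $D_B=B\cdot\nabla$, $D_0=B_0\cdot\nabla$, and
\[
\beta=B-B_0,\qquad Q=g\rho_0',\qquad \ell=\rho_0^{-1/2},\qquad Z^\pm=\sqrt{\rho_0}\,V\pm\beta .
\]
\end{notation}

\begin{notation}
$\|f\|$ and $\|f\|_s$ are the norms of $L^2(\Omega)$ and $H^s(\Omega)$. A cell is a set $(j,j+1)\times\T^2\subset\Omega$ with $j\in\mathbb Z$, and
\[
\|f\|_{s,a}=\sum_{|\alpha|\le s}\|e^{a|x|}\partial^\alpha f\|,\qquad
[f]_s=\sup_{\text{cells}}\|f\|_{H^s(\text{cell})}.
\]
\end{notation}

The perturbation satisfies
\begin{equation}\label{full}
\rho D_tV-D_B\beta+\nabla q=g(\rho-\rho_0)e_1,\qquad D_t\beta=D_BV,\qquad D_t\rho=0,
\end{equation}
with $\dv V=\dv\beta=0$ and $\nabla q\in L^2$. In terms of the vertical displacement $\eta$, the linearized system is
\begin{equation}\label{lin}
\begin{gathered}
\rho_0V_t-D_0\beta+Q\eta e_1+\nabla q=0,\qquad \beta_t=D_0V,\\
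\eta_t=V_1,\qquad D_0\eta=\beta_1,\qquad \dv V=\dv\beta=0 .
\end{gathered}
\end{equation}
The potential energy of a divergence-free displacement $\xi$ is
\begin{equation}\label{dW}
\delta W(\xi)=\int_\Omega |D_0\xi|^2+Q|\xi_1|^2 .
\end{equation}
We define the growth rate $\Lambda\ge0$ and the critical field $b_c\in[0,\infty]$ by
\begin{equation}\label{bc}
\Lambda^2=\sup_{\phi}\frac{\int_I(-Q\phi^2-b^2\phi'^2)\,dx}{\int_I\rho_0\phi^2\,dx},\qquad
b_c^2=\sup_{\phi}\frac{\int_I-Q\phi^2\,dx}{\int_I\phi'^2\,dx},
\end{equation}
where $0\ne\phi\in C_c^\infty(I)$. The first quotient is that of \cite[Section 4, example (3)]{H}. Clearly $\Lambda>0$ if and only if $b<b_c$.

We take initial data with $\rho^\ini-\rho_0$, $V^\ini$, $\beta^\ini\in C_c^\infty(\Omega)$, $\dv V^\ini=\dv\beta^\ini=0$, and $\rho^\ini=\rho_0$ for $x\notin\mathcal K$. Such data are called \emph{admissible} if one of the following holds.

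\smallskip
(A) They are independent of $z$. All three components of $V^\ini$ and $\beta^\ini$ are allowed.

(B) They are \emph{frozen-in}: there is a smooth function $\eta^\ini$, vanishing on the floor in Case II, such that
\begin{equation}\label{frozen}
\rho^\ini=\rho_0(x-\eta^\ini),\qquad B^\ini\cdot\nabla(x-\eta^\ini)=b .
\end{equation}

Condition \eqref{frozen} does not restrict the velocity. It holds whenever $(\rho^\ini,B^\ini)$ is obtained from $(\rho_0,B_0)$ by a volume-preserving displacement of the fluid, which is the kind of perturbation the energy principle is about. The size of the data is
\[
\varepsilon=\|\rho^\ini-\rho_0\|_m+\|(V^\ini,\beta^\ini)\|_{m,a}+[\eta^\ini]_m ,
\]
where the last term is omitted in class (A). Our main result is the following.

\begin{theorem}\label{T1}
Let $b>b_c$, let $m\ge3$ be an integer and let $a>0$. There are $\varepsilon_0>0$ and $C$, depending only on $\rho_0,B_0,g,\mathcal K,m,a$, with the following property. For all admissible data of size $\varepsilon\le\varepsilon_0$, the solution of \eqref{mhd} is smooth for all $t\ge0$, and
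\[
\sup_{t\ge0}\Big\{\|\rho(t)-\rho_0\|_m+\|(V,B-B_0)(t)\|+[(V,B-B_0)(t)]_m\Big\}\le C\varepsilon .
\]
\end{theorem}

The threshold cannot be lowered.

\begin{theorem}\label{T2}
Let $0<b<b_c$. There are $\varepsilon_1>0$ and a divergence-free $\varphi\in C_c^\infty(\Omega)$ such that, for every small $\delta>0$, the solution with the frozen-in data $(\rho_0,\delta\varphi,B_0)$ is smooth up to a time $T^\delta=O(|\ln\delta|)$ at which $\|V(T^\delta)\|\ge\varepsilon_1$.
\end{theorem}

\begin{remark}
In Case II, $b_c$ is always finite. Thus a strong enough vertical field holds a heavy ideal fluid above a light one forever, whatever the density ratio. In Case I, $b_c$ is finite exactly when $\int\rho_0'>0$. See Section 4.
\end{remark}

\begin{remark}
Theorem \ref{T2} adapts the theorem of \cite{H} to our domains and is included to show that Theorem \ref{T1} is sharp. We do not treat $b=b_c$, horizontal fields, compressible fluids, or three-dimensional data which violate \eqref{frozen}.
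\end{remark}

The linear theory of the magnetic Rayleigh--Taylor problem goes back to Kruskal and Schwarzschild \cite{KS}; see also \cite{Ch}. The energy principle is due to Bernstein, Frieman, Kruskal and Kulsrud \cite{BFKK}. Nonlinear instability of smooth ideal profiles was proved by Hwang and Guo \cite{HG} without a magnetic field and by Hwang \cite{H} with one. The nonlinear inhibition theorems known to us all use dissipation. Wang \cite{W} found the sharp threshold, in terms of the vertical component of the field, for two viscous non-resistive layers in a slab. Jiang and Jiang treated viscous fluids with continuous density and related the threshold to the potential energy; see \cite{JJ} and its references. Both works use frozen-in data. Jiang, Jiang and Zhao proved inhibition by a horizontal field in two dimensions, with velocity damping \cite{JJZ1} and with viscosity \cite{JJZ2}.

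For ideal MHD with constant density, global solutions near a uniform field were constructed by Bardos, Sulem and Sulem \cite{BSS}; see also \cite{HXY,CL,WZ}. The mechanism is that only counter-propagating Alfv\'en waves interact, and these separate. It has been extended to free boundaries \cite{CL2,C}, and by Cai to inhomogeneous fluids (see the account in \cite{QWXZ}). To our knowledge none of this work allows a destabilizing gravitational force. We use the same mechanism outside the stratified layer.

Inside the layer there are two obstacles. First, buoyancy and reflection couple the two families of waves at order one, so near $b_c$ the problem is not a perturbation of free propagation. Second, the linearized system may have time-periodic solutions of finite energy, so an argument based on decay cannot cover all profiles.

The crucial point is that only high frequencies need to leave the layer, because the conserved energy controls the rest. For the highest derivatives the pressure is of lower order, and the vertical displacement obeys a one-dimensional wave equation along each field line. The condition $b>b_c$ implies that no solution of this equation can hide in the layer. We express this as an observability inequality, proved by the compactness--uniqueness method of control theory \cite{RT,BLR}. Radiation along the field lines then acts on the highest derivatives as a damping. Exponential weights allow a weak incoming wave to cross an outgoing wave train of any length.

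The article is arranged as follows. Section 2 contains the variational inequalities and Section 3 the linear estimates. Examples are given in Section 4. In Section 5 we derive the energy estimates for the full system. Theorems \ref{T1} and \ref{T2} are proved in Sections 6 and 7.

We record three identities for later use. Since $\dv\beta=0$,
\begin{equation}\label{curl}
\ell^2D_0\beta=\nabla\times(\ell^2\beta\times B_0)-(\ell^2)'(b\beta-\beta_1B_0).
\end{equation}
Where $\rho_0$ is constant,
\begin{equation}\label{null}
\begin{aligned}
V\cdot\nabla V-\ell^2\beta\cdot\nabla\beta&=\tfrac12\ell^2\,(Z^-\cdot\nabla Z^++Z^+\cdot\nabla Z^-),\\
V\cdot\nabla\beta-\beta\cdot\nabla V&=\tfrac12\ell\,(Z^-\cdot\nabla Z^+-Z^+\cdot\nabla Z^-).
\end{aligned}
\end{equation}
The wave $Z^+$ travels toward $x=-\infty$ and $Z^-$ toward $x=+\infty$. Thus $Z^\pm$ is the incoming wave in the region $\pm x\gg1$.

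\section{Variational framework}

We first reduce Case II to the whole line. Choose $r_0>0$ with $\mathcal K\subset(-\infty,-2r_0]$. Extend $\rho_0,\rho,q,V_2,V_3,B_1$ evenly in $x$, and $V_1,B_2,B_3,\eta$ oddly. Replace $g$ by a smooth odd function $g(x)$ which equals the original constant for $x\le-r_0$. The extended data are smooth, $Q$ is even, and \eqref{full} preserves these parities. A solution of the extended problem solves the original one as long as $\rho=\rho_0$ for $|x|<r_0$, which we check in Section 5.

From now on $\Omega=\R\times\T^2$ in both cases, and the parities are understood in Case II. Fix an integer $R$ with $\mathcal K\subset[-R+2,R-2]$, and put
\[
\Omega_r=(-r,r)\times\T^2,\qquad \Omega'=\Omega_{R+3}.
\]

\begin{lemma}\label{L1}
Let $b>b_c$ and $r\ge R$. There is $c>0$ such that
\[
\int_{-r}^r b^2|\phi'|^2+Q|\phi|^2\ge c\|\phi\|^2_{H^1(-r,r)}
\]
for all $\phi\in H^1(-r,r)$, with $\phi(0)=0$ in Case II.
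\end{lemma}

\begin{proof}
Extend $\phi$ so that it goes linearly to zero on $r\le|x|\le r+n$. This adds $O(1/n)$ to $\int|\phi'|^2$. Letting $n\to\infty$ in \eqref{bc}, we see that the form is at least $(b^2-b_c^2)\int_{-r}^r|\phi'|^2$. If the lemma were false, a normalized sequence would therefore converge in $H^1$ to a nonzero constant at which this nonnegative form vanishes. In Case II this contradicts $\phi(0)=0$. In Case I the Euler--Lagrange equation gives $Q\equiv0$, whereas $\rho_0$ is not constant.
\end{proof}

Inequalities of this kind survive when the field lines are slightly bent.

\begin{lemma}\label{L2}
Let $B$ be smooth and divergence-free, with $|B-B_0|\le\omega$ and $\omega$ small. Then
\begin{equation}\label{poin}
\|w\|_{L^2(\Omega')}\le C\big(\|w\|_{L^2(\Omega_R)}+\|D_Bw\|_{L^2(\Omega')}\big).
\end{equation}
Suppose in Case II that $w=0$ on $\{x=0\}$. If $b>b_c$ and $r\in\{R,R+3\}$, then
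\begin{equation}\label{coer}
\int_{\Omega_r}|D_Bw|^2+Qw^2\ge c\int_{\Omega_r}|D_Bw|^2+w^2 .
\end{equation}
For any $b>0$, any fixed $\nu>\Lambda$ and $w\in H^1(\Omega)$,
\begin{equation}\label{coer2}
\int_\Omega|D_Bw|^2+(Q+\nu^2\rho_0)w^2\ge c\int_\Omega|D_Bw|^2+w^2 .
\end{equation}
\end{lemma}

\begin{proof}
The field lines are graphs $x\mapsto(x,Y(x,p))$ with $Y(0,p)=p\in\T^2$. Conservation of flux gives $B_1(x,Y)\det\partial_pY=B_1(0,p)$. Hence the volume element is $(1+O(\omega))\,dx\,dp$, uniformly in $x$, and $D_B=(b+O(\omega))\frac{d}{dx}$ along each line. On each line we apply, respectively, the Poincar\'e inequality, Lemma \ref{L1}, or the definition of $\Lambda$. We then integrate in $p$ and absorb the $O(\omega)$ errors.
\end{proof}

\section{Linear growth rate and linear estimates}

We begin with the pressure.

\begin{lemma}\label{L3}
There is $a_0>0$, depending only on $\rho_0$, with the following property. Let $0\le a\le a_0$, $m\ge3$ and $\frac12\min\rho_0\le\rho\le2\max\rho_0$. If $\nabla q,\Psi\in L^2$ and $\dv(\rho^{-1}\nabla q-\Psi)=0$, then
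\[
\|\nabla q\|_{m-1,a}\le C(\|\rho-\rho_0\|_m)\,\|\Psi\|_{m-1,a}.
\]
For $\rho=\rho_0$ this holds for all $m\ge1$.
\end{lemma}

\begin{proof}
The field $J=\rho^{-1}\nabla q-\Psi$ is divergence-free and square integrable, so its flux through every horizontal section is zero. Let $\bar q(x)$ be the horizontal average of $q$, and let $f=\min(e^{2a|x|},n)$. By the Poincar\'e inequality on $\T^2$,
\[
\int fJ\cdot\nabla q=\int fJ\cdot\nabla(q-\bar q)=-\int f'J_1(q-\bar q)\le 2a\|\sqrt fJ\|\,\|\sqrt f\nabla q\| .
\]
For small $a$ this gives $\|\sqrt f\nabla q\|\le C\|\sqrt f\Psi\|$. Let $n\to\infty$. The higher derivatives follow from interior elliptic estimates on each cell, summed with the weight.
\end{proof}

Next we construct a solution which grows at almost the rate $\Lambda$. As in \cite{HG,H}, this rate is approached at large wave numbers.

\begin{lemma}\label{L4}
Let $0<b<b_c$. There are $\lambda\in(\frac{12}{13}\Lambda,\Lambda]$ and a divergence-free $\varphi\in C_c^\infty$, vanishing near $x=0$ in Case II, such that the solution of \eqref{lin} with data $(V,\beta,\eta)=(\varphi,0,0)$ satisfies, for $t\ge0$ and every $s$,
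\[
\|V(t)\|\ge ce^{\lambda t},\qquad \|(V,V_t,\beta,\eta)(t)\|_s\le C_se^{\lambda t}.
\]
\end{lemma}

\begin{proof}
For $0\ne k\in\mathbb Z^2$ put
\begin{equation}\label{kt}
\tilde k=(-k\cdot B_0'/b,\ k)\in\R^3,\qquad\text{so that}\quad \tilde k\cdot B_0=0 .
\end{equation}
Let $H_k$ be the space of divergence-free $L^2$ fields $\xi=e^{i\tilde k\cdot(x,y,z)}\hat\xi(x)$, with squared norm $\int\rho_0|\xi|^2$. On $H_k$, $D_0$ acts as $b\,\partial_x$ on $\hat\xi$. Thus $\delta W$ is a closed form with domain $\{\hat\xi\in H^1\}$, and it defines a self-adjoint operator $\mathcal L_k\ge-\Lambda^2$. The term containing $Q$ is relatively compact, so the negative spectrum consists of eigenvalues.

For $\phi\in C_c^\infty(I)$, extended oddly in Case II, the field with
\[
\hat\xi_1=\phi,\qquad(\hat\xi_2,\hat\xi_3)=(i\phi'-\tilde k_1\phi)\,k/|k|^2
\]
belongs to $H_k$. Let $|k|\to\infty$ with $k\cdot B_0'/|k|\to0$. The horizontal components tend to zero in $H^1$, so the bottom of the spectrum tends to $-\Lambda^2$. Fix $k$ for which it is an eigenvalue $-\lambda^2$ with $\lambda>\frac{12}{13}\Lambda$.

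An element of $H_k$ is determined by $\hat\xi_1\in H^1$ and by the horizontal component orthogonal to $k$, which is in $L^2$. Hence smooth compactly supported fields, vanishing near $x=0$ in Case II, are dense. Choose one, $\varphi$, which is not orthogonal to the eigenfunction, and solve $\xi_{tt}+\mathcal L_k\xi=0$ with $\xi(0)=0$, $\xi_t(0)=\varphi$. Then $(V,\beta,\eta)=(\xi_t,D_0\xi,\xi_1)$ solves \eqref{lin}, and projection on the eigenfunction gives the lower bound.

By \eqref{curl} and Lemma \ref{L3}, $\|\nabla q\|_s\le C_s\|(\beta,\eta)\|_s$. The usual energy estimates therefore show that the solution lies in every $H^s$. Each $\partial_t^j\xi$ solves the same equation, so the spectral theorem gives $\|\partial_t^j(V,\beta,\eta)\|\le C_je^{\lambda t}$. Horizontal derivatives only produce powers of $k$. The $x$ derivatives are estimated inductively from
\[
D_0V=\beta_t,\qquad D_0\eta=\beta_1,\qquad D_0\beta=\rho_0V_t+Q\eta e_1+\nabla q .
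\]
Finally we take real parts, which halves the squared norms since $k\neq0$.
\end{proof}

In the stable case we need an observability inequality in two variables $(t,\theta)$. Fix $T_0>1+(2R+4)\max\sqrt{\rho_0}/b$, and set
\begin{gather*}
S=\{|t|<T_0,\ |\theta|<R+2\},\\
S_0=S\cap\{|t|<1\},\qquad S_1=S\cap\{|\theta|>R+1\},\\
\Box_\kappa=\rho_0(\theta)\partial_t^2-b^2\partial_\theta^2+\kappa Q(\theta),\qquad \kappa_0=b^2/|B_0|^2 .
\end{gather*}

\begin{lemma}\label{L5}
Let $b>b_c$. For every $\gamma>0$ there is $C_\gamma$ such that
\[
\|w\|^2_{L^2(S_0)}\le\gamma\|w\|^2_{H^1(S)}+C_\gamma\Big(\|(w_t,w_\theta)\|^2_{L^2(S_1)}+\|\Box_\kappa w\|^2_{H^{-2}(S)}\Big)
\]
for all $\kappa\in[\kappa_0,1]$ and all complex $w\in H^1(S)$, with $w|_{\theta=0}=0$ in Case II.
\end{lemma}

\begin{proof}
Otherwise there are $\kappa_n\to\kappa$ and a sequence $w_n$, bounded in $H^1(S)$, with $\|w_n\|_{L^2(S_0)}=1$, for which the bracket tends to zero. By Rellich's theorem, a weak limit $w$ satisfies $\|w\|_{L^2(S_0)}=1$, $\Box_\kappa w=0$ in $S$, and $w_t=w_\theta=0$ in $S_1$. In Case II it vanishes at $\theta=0$.

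After mollification in $t$, $w_t$ is a smooth solution which vanishes for $\theta>R+1$. We regard $\theta$ as the evolution variable. Finite speed of propagation and the choice of $T_0$ give $w_t=0$ in $S_0$. Thus $w=\phi(\theta)$ in $S_0$, where $b^2\phi''=\kappa Q\phi$ and $\phi'=0$ near both endpoints. Consequently
\[
0=\int b^2|\phi'|^2+\kappa Q|\phi|^2\ge\kappa\int b^2|\phi'|^2+Q|\phi|^2 .
\]
Lemma \ref{L1} gives $\phi=0$, a contradiction.
\end{proof}

\section{Examples}

(1) Heavy fluid above light fluid, over a floor. In Case II we have $\phi(x)^2\le|x|\int\phi'^2$, and so
\[
b_c^2\le g\int_I|x|\max(-\rho_0',0)\,dx<\infty .
\]
Suppose that $\rho_0'\le0$ and that the transition, with total jump $[\rho]$, concentrates at height $H$. Testing with $\min(|x|,H)$, cut off slowly at infinity, shows that $b_c^2\to g[\rho]H$. This is the critical value of \cite{W} when the upper layer is infinitely thick.

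\smallskip
(2) An inversion in an unbounded fluid. In Case I, if $b_c<\infty$, then Lemma \ref{L1} with $\phi=1$ gives $\int Q>0$. Conversely, if $\int Q>0$, then
\[
\int Q\phi^2=\phi(0)^2\int Q+O\big(|\phi(0)|\,\|\phi'\|_{L^2}+\|\phi'\|_{L^2}^2\big)\ge-C\|\phi'\|_{L^2}^2 .
\]
Thus a finite field stabilizes the layer exactly when the fluid far below is heavier than the fluid far above. This agrees with \cite[Lemma 4]{H}. In both cases, $b_c=0$ if and only if there is no inversion.

\smallskip
(3) A stable profile with a wave that does not decay. In Case I let $B_0=be_1$. The displacement $\xi=\cos(\varpi t)\,(\phi\cos y,-\phi'\sin y,0)$ gives a solution of \eqref{lin} if
\begin{equation}\label{trap}
(g\phi+\varpi^2\phi')\rho_0'=\varpi^2\rho_0n+b^2n'',\qquad n=\phi-\phi''.
\end{equation}
Take $n=\exp(-1/(1-x^2))$ for $|x|<1$ and $n=0$ elsewhere, so that $n''\ge-C_0n$. Take $\phi=\frac12e^{-|x|}*n$, so that $|\phi'|\le\phi$, and let $0<\varpi^2<g$. Then \eqref{trap} is a regular linear equation for $\rho_0$. A solution with $\rho_0(-1)>C_0b^2/\varpi^2$ is nondecreasing, nonconstant, and constant on each side of $[-1,1]$. For this profile $b_c=0$, so Theorem \ref{T1} applies, although \eqref{lin} has an exponentially localized time-periodic solution.

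\section{Energy estimates}

Decreasing $a$ only decreases $\varepsilon$, so we assume $a\le a_0$. We use the standard local theory in the following form; compare \cite{Se} and \cite[Lemma 6]{H}.

\begin{lemma}\label{L6}
For smooth compactly supported perturbations with $\frac12\min\rho_0\le\rho^\ini\le2\max\rho_0$, the system \eqref{full} has a unique maximal solution with $(\rho-\rho_0,V,\beta,\nabla q)\in C([0,T^*);H^s)$ for every $s$. The solution is also continuous in each norm $\|\cdot\|_{s,a}$. If $T^*<\infty$, then $\|(\rho-\rho_0,V,\beta)\|_3$ is unbounded.
\end{lemma}

Indeed, apart from the pressure the system is symmetric hyperbolic. After an integration by parts, only $s-1$ derivatives of $\nabla q$ enter the $H^s$ energy estimate, and Lemma \ref{L3} bounds them. The same estimate holds, uniformly in $n$, with the weights $\min(e^{2a|x|},n)$ used in the proof of that lemma. This gives the weighted statement.

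We now introduce the vertical displacement. In class (A), define $\eta^\ini$ by
\[
B^\ini\cdot\nabla\eta^\ini=\beta_1^\ini,\qquad\eta^\ini|_{x=0}=0 .
\]
This is a transport equation in which $x$ plays the role of time. Estimating the horizontal derivatives first, and then using the equation for the others, we get $\|\eta^\ini\|_{H^m(\Omega')}\le C\varepsilon$. In both classes, solve $D_t\eta=V_1$ with the datum $\eta^\ini$ and put
\[
\theta=x-\eta,\qquad\sigma=\rho-\rho_0(\theta).
\]
The induction equation says that $D_t$ and $D_B$ commute. Therefore
\begin{equation}\label{labels}
D_t\theta=D_t\sigma=0,\qquad D_B\theta=b,\qquad D_B\eta=\beta_1 .
\end{equation}
In class (B), $\sigma\equiv0$. Our norms are $L_j=\|(V,\beta,\eta)\|_{H^j(\Omega')}$ and
\[
N=\sum_{|\alpha|\le m}\big(\|e^{ax}\partial^\alpha Z^+\|+\|e^{-ax}\partial^\alpha Z^-\|\big)+L_m+\|\sigma\|_m .
\]
The weights are large on incoming waves and small on outgoing waves. We have $N(0)\le C\varepsilon$.

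Until the end of Section 6 we assume that $b>b_c$ and that
\begin{equation}\label{boot}
N(t)+[(V,\beta)(t)]_m\le\omega\qquad\text{for }0\le t\le T<T^*,
\end{equation}
where $\omega$ is small. \emph{All constants are independent of $\omega$, $\varepsilon$ and $T$.} Error terms will be measured by
\[
\E=L_{m-1}+\omega N+\|\sigma\|_m\le2N .
\]

By \eqref{boot}, $V$ and $\beta$ are $O(\omega)$ in $C^1(\Omega)$, and $\eta$ is $O(\omega)$ in $C^1(\Omega')$. The field lines are graphs over the $x$ axis, and $\theta$ increases along them. Initially $\rho$ is constant on each of the sets $\{\pm\theta\ge R-1\}$. This persists by transport, and these sets contain $\{\pm x\ge R\}$. Hence
\begin{equation}\label{far}
\rho=\rho_0(x)=\rho_0(\theta)\quad\text{and}\quad\sigma=0\qquad\text{for }|x|\ge R .
\end{equation}
In Case II the same argument, applied to $\{|\theta|<3r_0/2\}$, gives $\rho=\rho_0$ for $|x|<r_0$, as required in Section 2.

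\begin{lemma}\label{L7}
On $[0,T]$ we have $\|(V,\beta)\|+L_0+\|\sigma\|_m\le C\varepsilon$. Consequently, for every $\gamma>0$,
\begin{equation}\label{small}
\E N\le(\omega+\gamma)N^2+C_\gamma\varepsilon^2 .
\end{equation}
\end{lemma}

\begin{proof}
We first bound $\sigma$ in class (A). On functions independent of $z$, the vector fields $Y_1=B_1\partial_x+B_2\partial_y$ and $Y_2=\theta_x\partial_y-\theta_y\partial_x$ commute with $D_t$. Hence each $\|Y_1^iY_2^j\sigma\|$ is constant in time. These fields differ by $O(\omega)$ in $H^{m-1}(\Omega')$ from two independent constant fields, and multiplication by $H^{m-1}(\Omega')$ is bounded on $H^j(\Omega')$ for $0\le j\le m-1$. Thus $\sum_{i+j\le m}\|Y_1^iY_2^j\sigma\|$ is equivalent to $\|\sigma\|_m$, and $\|\sigma(t)\|_m\le C\varepsilon$.

Next put
\[
\Pi=\int_\theta^xg(r)\big(\rho_0(r)-\rho_0(\theta)-\sigma\big)\,dr .
\]
This function vanishes for $|x|\ge R$. By \eqref{labels}, $D_t\Pi=-g(\rho-\rho_0)V_1$. Therefore \eqref{full} gives
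\[
\frac{d}{dt}\int_\Omega\rho|V|^2+|\beta|^2+2\Pi=0 .
\]
By Taylor's formula, $2\Pi=Q\eta^2+O(|\eta|^3+|\sigma||\eta|)$. Since $\beta_1=D_B\eta$, inequality \eqref{coer} on $\Omega'$ shows that the conserved quantity is at least $c(\|(V,\beta)\|^2+L_0^2)-C\|\sigma\|^2$. Initially it is at most $C\varepsilon^2$. This proves the first claim. The second follows from $L_{m-1}\le\frac\gamma2L_m+C_\gamma L_0$.
\end{proof}

For the highest derivatives we use the commuting vector fields $\Gamma=(\ell D_0,\partial_y,\partial_z)$. For $|\alpha|=m$ let
\begin{equation}\label{vhw}
v=\ell\,\Gamma^\alpha(\ell^{-1}V),\qquad h=\Gamma^\alpha\beta,\qquad w=\Gamma^\alpha\eta,\qquad\pi=\Gamma^\alpha q .
\end{equation}
The factors $\ell$ are placed so that no linear commutator of top order appears.

\begin{lemma}\label{L8}
These functions satisfy
\begin{align}
\rho D_tv-D_Bh+Qwe_1+\nabla\pi&=G_1,& D_th-D_Bv&=G_2&&\text{in }\Omega,\label{top1}\\
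D_tw-v_1&=G_3,& D_Bw-h_1&=G_4&&\text{in }\Omega',\label{top2}
\end{align}
where
\[
\|e^{a|x|}(\pi,G_1,G_2)\|+\|(G_3,G_4)\|_{L^2(\Omega')}\le C\E .
\]
Moreover $\dv v$ and $\dv h$ vanish for $|x|\ge R$, and
\[
\|(\dv v,\dv h,\nabla\pi)\|_{L^2(\Omega')}\le CN .
\]
If $\alpha_1\ge1$, then $\|w\|_{L^2(\Omega')}\le C\E$.
\end{lemma}

\begin{proof}
Write the momentum equation as
\begin{equation}\label{mom}
D_tV+\rho^{-1}\nabla q=\ell^2D_0\beta+A\cdot\nabla\beta+(r-\ell^2Q\eta)e_1,
\end{equation}
where $A=\rho^{-1}B-\ell^2B_0$ and $r=g\rho^{-1}(\rho-\rho_0)+\ell^2Q\eta$. Since $\rho=\rho_0(x-\eta)+\sigma$, we have $\|A\|_{H^m(\Omega')}\le C\omega$. Also $r$ vanishes outside $\Omega_R$, and $\|r\|_m\le C(\omega N+\|\sigma\|_m)$.

We first estimate the pressure. By \eqref{curl}, $\dv(\rho^{-1}\nabla q-\Psi)=0$ with
\[
\Psi=A\cdot\nabla\beta-V\cdot\nabla V+(r-\ell^2Q\eta)e_1-(\ell^2)'(b\beta-\beta_1B_0).
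\]
Clearly $\|\Psi\|_{H^{m-1}(\Omega_R)}\le C\E$. On a cell outside $\Omega_R$, \eqref{far} and \eqref{null} bound the $H^{m-1}$ norm of $\Psi$ by
\begin{equation}\label{cell}
C\|Z^+\|_{H^m(\text{cell})}\|Z^-\|_{H^m(\text{cell})}.
\end{equation}
The outgoing factor is at most $C\omega$. The incoming factors, multiplied by $e^{a|x|}$, have square sum at most $CN^2$. Thus $\|\Psi\|_{m-1,a}\le C\E$, and Lemma \ref{L3} gives
\begin{equation}\label{press}
\|\nabla q\|_{m-1,a}\le C\E .
\end{equation}
This bounds $\pi$. Since $V$ and $\beta$ are divergence-free, $\dv\Psi$ contains only first derivatives of the unknowns, and $\|\dv\Psi\|_{H^{m-1}(\Omega_{R+4})}\le CN$. Interior regularity gives $\|\nabla q\|_{H^m(\Omega')}\le CN$, which bounds $\nabla\pi$.

Now apply $\ell\Gamma^\alpha\ell^{-1}$ to \eqref{mom}, apply $\Gamma^\alpha$ to $D_t\beta=D_BV$ and to $D_t\eta=V_1$, and apply $\ell^{-1}\Gamma^\alpha\ell$ to $D_B\eta=\beta_1$. These three operators have the same principal part. Outside $\Omega_R$ they coincide and have constant coefficients. Since $\Gamma^\alpha$ commutes with $\ell D_0$,
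\begin{gather*}
\ell\Gamma^\alpha(\ell D_0\beta)=\ell^2D_0h,\qquad
\ell^{-1}\Gamma^\alpha(\ell D_0\eta)=D_0w,\\
\Gamma^\alpha D_0V=D_0v+b[\Gamma^\alpha,\ell'](\ell^{-1}V).
\end{gather*}
Hence all linear errors in $(V,\beta,\eta)$ are supported in $\Omega_R$ and have order at most $m-1$. They are bounded by $CL_{m-1}$. The pressure error
\[
\ell\Gamma^\alpha(\ell^{-1}\rho^{-1}\nabla q)-\rho^{-1}\nabla\pi
\]
is supported in $\Omega_R$ and bounded by $C\|\nabla q\|_{m-1}\le C\E$.

The remaining errors, apart from $r$, have the form $\mathcal P(X\cdot\nabla f)-X\cdot\nabla\mathcal P'f$. Here $\mathcal P,\mathcal P'$ are two of our operators, $X\in\{V,\beta,A\}$ and $f\in\{V,\beta,\eta\}$. As $m\ge3$, the norm of such a term in $L^2(\Omega')$ is at most $C\|X\|_{H^m(\Omega')}\|f\|_{H^m(\Omega')}\le C\omega N$. On a cell outside $\Omega_R$, the terms occurring in $G_1$ and $G_2$ combine as in \eqref{null}, so they are bounded by \eqref{cell}. This proves the estimates for the $G_j$.

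The claims about $\dv v$ and $\dv h$ hold because these are commutators of order $m$ applied to divergence-free fields. Finally, if $\alpha_1\ge1$, then $w$ is a derivative of order $m-1$ of $\ell D_0\eta=\ell(\beta_1-\beta\cdot\nabla\eta)$, and so it is bounded by $C(L_{m-1}+\omega N)$.
\end{proof}

Put $W^\pm=\sqrt\rho\,v\pm h$. Outside $\Omega_R$ we have $W^\pm=\Gamma^\alpha Z^\pm$. The next identity will be used with three different weights.

\begin{lemma}\label{L9}
Let $f(t,x)$ be locally Lipschitz, with $|f|+|f_t|+|f_x|\le Ce^{2a|x|}$. Then
\begin{multline}\label{id}
\frac{d}{dt}\int f|W^\pm|^2=\int(f_t\mp b\ell f_x)|W^\pm|^2\\
\pm\int b\ell'f\,W^+\cdot W^--2\int\ell fQw\,W_1^\pm+\mathcal R,
\end{multline}
where
\[
|\mathcal R|\le C\E\,\big\|e^{-a|x|}(|f|+|f_x|)W^\pm\big\|+C\E N\sup_{|x|\le R}|f| .
\]
\end{lemma}

\begin{proof}
From \eqref{top1} and $D_t\rho=0$ we obtain
\begin{multline*}
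\big(\partial_t+(\mp\ell B_0+\zeta^\pm)\cdot\nabla\big)W^\pm+\rho^{-1/2}\nabla\pi\\
=\pm\tfrac12b\ell'(W^++W^-)-\ell Qwe_1+G^\pm,
\end{multline*}
where $\zeta^\pm=V\mp(\rho^{-1/2}B-\ell B_0)$ and $\|e^{a|x|}G^\pm\|\le C\E$. On the right we have replaced $D_B\rho^{-1/2}$ by $b\ell'$ and $\rho^{-1/2}$ by $\ell$. The differences are $O(\omega)$ and are supported in $\Omega_R$.

Multiply by $2fW^\pm$ and integrate by parts. The terms $b\ell'f|W^\pm|^2$ cancel, and \eqref{id} holds with
\[
\mathcal R=\int\dv(f\zeta^\pm)\,|W^\pm|^2+2\pi\,\dv(f\rho^{-1/2}W^\pm)+2fW^\pm\cdot G^\pm .
\]
In $\Omega_R$, $\zeta^\pm$ is $O(\omega)$ in $C^1$. Outside, $\zeta^\pm=\ell Z^\mp$ is divergence-free, and the $L^2$ norm of $|\zeta^\pm||W^\pm|$ on a cell is bounded by \eqref{cell}. Thus
\[
\big\|e^{a|x|}(|\zeta^\pm|+|\dv\zeta^\pm|)W^\pm\big\|\le C\omega N .
\]
Finally, $\dv(\rho^{-1/2}W^\pm)$ vanishes outside $\Omega_R$ and has norm at most $CN$. The bound for $\mathcal R$ follows from Lemma \ref{L8}.
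\end{proof}

\section{Nonlinear stability}

Let $x_R=\operatorname{sgn}(x)\max(|x|-R,0)$. We split the top-order energy into its parts outside and inside the layer:
\begin{align*}
\Oo^2&=\sum_{|\alpha|=m}\int_{|x|>R}e^{2ax_R}|W^+|^2+e^{-2ax_R}|W^-|^2,\\
\mathcal I^2&=\sum_{|\alpha|=m}\|(v,h,w)\|^2_{L^2(\Omega_R)} .
\end{align*}
The operators $\Gamma^\alpha$ span the derivatives of order $m$, modulo lower orders. Hence \eqref{poin} and \eqref{top2} give $L_m\le C(\Oo+\mathcal I+\E)$. The lower weighted derivatives in $N$ are controlled by the highest ones through the Hardy inequality $a\|e^{\pm ax}f\|\le\|e^{\pm ax}\partial_xf\|$. Therefore
\begin{equation}\label{equiv}
c(\Oo^2+\mathcal I^2)\le N^2\le C(\Oo^2+\mathcal I^2+\E N).
\end{equation}

The key step is to show that the displacement inside the layer is seen from outside.

\begin{lemma}\label{L10}
For every $\gamma>0$ there is $C_\gamma$ such that, whenever $|\alpha|=m$ and $\mathcal J=[t_0-T_0,t_0+T_0]\subset[0,T]$,
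\[
\int_{t_0-1}^{t_0+1}\|w\|^2_{L^2(\Omega_R)}\,dt\le\gamma\int_{\mathcal J}N^2\,dt+C_\gamma\int_{\mathcal J}(\Oo^2+\E^2)\,dt .
\]
\end{lemma}

\begin{proof}
If $\alpha_1\ge1$ this follows from Lemma \ref{L8}, so let $\alpha_1=0$. Denote by $\mathbf N,\mathbf O,\mathbf E$ the norms of $N,\Oo,\E$ in $L^2(\mathcal J)$. Note that $\omega\mathbf N\le\mathbf E$.

\emph{Step 1: straightening the field lines.} At time $t_0$, label each field line by the point $p\in\T^2$ at which it crosses $\{x=0\}$. Extend $p$ to $t\in\mathcal J$ by $D_tp=0$. Then $D_Bp=0$, and $(t-t_0,\theta,p)$ are coordinates in which
\[
D_t=\partial_t,\qquad D_B=b\,\partial_\theta .
\]
Since $\mathcal J$ has fixed length, \eqref{boot} shows that on $\Omega'$ the map $(\theta,p)$ differs from $(x,(y,z)-xB_0'/b)$ by $O(\omega)$ in $C^1$. In particular $S\times\T^2$ lies in $\mathcal J\times\Omega'$, the set $S_1\times\T^2$ lies in $\{|x|>R\}$, and $S_0\times\T^2$ contains $(t_0-1,t_0+1)\times\Omega_R$. In Case II, $\{\theta=0\}=\{x=0\}$, and $w$ vanishes there.

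The volume element is $j\,d\theta\,dp$ with $j=1+O(\omega)$. For a function $f$ and a vector field $u$,
\begin{equation}\label{piola}
\nabla f=\nabla^0f+O(\omega)\nabla f,\qquad
j\,\dv u=\nabla^0\cdot u+\nabla_{\theta,p}\cdot(O(\omega)u).
\end{equation}
Here $O(\omega)$ denotes bounded matrices, and $\nabla^0$ is the constant-coefficient operator which acts on the Fourier mode $e^{ik\cdot p}$ as $e_1\partial_\theta+i\tilde k$, with $\tilde k$ as in \eqref{kt}. A subscript $k$ will denote Fourier coefficients in $p$. By \eqref{top2},
\begin{equation}\label{wk}
\sum_k\|w_k\|^2_{H^1(S)}\le C\mathbf N^2,\qquad
\sum_k\|\nabla_{t,\theta}w_k\|^2_{L^2(S_1)}\le C(\mathbf O^2+\mathbf E^2).
\end{equation}

\emph{Step 2: high frequencies.} Let $|k|>k_0\ge1$, and put
\[
n_k=e_1-\frac{\tilde k_1\tilde k}{|\tilde k|^2},\qquad\kappa_k=n_k\cdot e_1\in[\kappa_0,1].
\]
Since $\rho=\rho_0(\theta)+\sigma$, the first equation in \eqref{top1} becomes
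\[
\rho_0(\theta)v_t-bh_\theta+Q(\theta)we_1+\nabla^0\pi=G-(\sigma v)_t .
\]
Here $|G|\le|G_1|+C\omega(|w|+|\nabla\pi|)$. By Lemma \ref{L8}, the functions $G$, $\sigma v$ and $\pi$ have norm at most $C\mathbf E$ in $L^2(S\times\T^2)$. We take Fourier coefficients and multiply by $n_k$, which is orthogonal to $\tilde k$. This gives
\begin{multline}\label{proj}
\rho_0\partial_t(n_k\cdot v_k)-b\,\partial_\theta(n_k\cdot h_k)+\kappa_kQw_k\\
=n_k\cdot G_k-\partial_t\,n_k\cdot(\sigma v)_k-\kappa_k\partial_\theta\pi_k .
\end{multline}
For $u=v$ or $u=h$, the second formula in \eqref{piola} gives
\[
i\tilde k\cdot u_k=(j\,\dv u)_k-\partial_\theta\big(u_1+O(\omega)u\big)_k-ik\cdot(O(\omega)u)_k .
\]
We divide by $|\tilde k|\ge|k|$ and use the bound for $\dv u$ in Lemma \ref{L8}. It follows that
\[
\sum_{|k|>k_0}\|n_k\cdot u_k-(u_1)_k\|^2_{H^{-1}(S)}\le C(k_0^{-2}+\omega^2)\mathbf N^2 .
\]
Now insert $v_1=w_t-G_3$ and $h_1=bw_\theta-G_4$ into \eqref{proj}. We obtain
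\[
\sum_{|k|>k_0}\|\Box_{\kappa_k}w_k\|^2_{H^{-2}(S)}\le C(k_0^{-2}\mathbf N^2+\mathbf E^2).
\]
Lemma \ref{L5} and \eqref{wk} then give, for every $\gamma'>0$,
\[
\sum_{|k|>k_0}\|w_k\|^2_{L^2(S_0)}\le(C\gamma'+C_{\gamma'}k_0^{-2})\mathbf N^2+C_{\gamma'}(\mathbf O^2+\mathbf E^2).
\]
Choosing first $\gamma'$ and then $k_0$, we make the coefficient of $\mathbf N^2$ as small as we wish.

\emph{Step 3: low frequencies.} Since $\alpha_1=0$, we have $w=\partial_yf$ or $w=\partial_zf$, where $\|f\|_{L^2(\Omega')}\le L_{m-1}$ and $\|\nabla f\|_{L^2(\Omega')}\le CN$. By \eqref{piola}, $w=\partial_{p_i}f+O(\omega)\nabla f$. Hence
\[
\sum_{|k|\le k_0}\|w_k\|^2_{L^2(S)}\le Ck_0^2\,\mathbf E^2 .
\]
Together with Step 2, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Assume \eqref{boot}. Let $0\le t_1\le t_2\le T$ and $M=\sup_{[t_1,t_2]}N^2$. In Steps 1--3, time integrals are taken over $[t_1,t_2]$.

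\emph{Step 1: radiation.} Use \eqref{id} with $f=e^{\pm2ax_R}$ for $W^\pm$, and add the two identities. Both weights equal $1$ in $\Omega_R$, so the terms containing $W^+\cdot W^-$ cancel. By \eqref{top2}, the terms containing $Q$ add up to
\[
-4\int\ell\sqrt\rho\,Qwv_1=-2\frac{d}{dt}\int Qw^2+O(\E N).
\]
Therefore the functional
\[
F=\tfrac12\Oo^2+\sum_{|\alpha|=m}\int_{\Omega_R}\rho|v|^2+|h|^2+Qw^2
\]
satisfies $F'+c\,\Oo^2\le C\E N$ and $F\le CN^2$. We also have
\[
F\ge c(\Oo^2+\mathcal I^2)-C\E N .
\]
For the terms with $\alpha_1=0$ this follows from \eqref{coer} and $h_1=D_Bw-G_4$. For the others it follows from $\|w\|_{L^2(\Omega')}\le C\E$. By \eqref{equiv} and \eqref{small} we conclude that $N^2\le C(F+\varepsilon^2)$ for small $\omega$. Integrating in time, we get
\begin{equation}\label{s1}
M+\int\Oo^2\le CN(t_1)^2+C\varepsilon^2+C\int\E N .
\end{equation}

\emph{Step 2: the layer.} Let $\chi(x)$ be a smooth cutoff which equals $1$ for $|x|\le R$ and $0$ for $|x|\ge R+1$. Use \eqref{id} with the Morawetz-type weights $f=\pm\chi e^{Kx}$, and add. In $\Omega_R$ the integrand on the right side is at most
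\[
e^{Kx}\big\{(C-Kb\ell)(|W^+|^2+|W^-|^2)+Cw^2\big\},
\]
with $C$ independent of $K$. We fix $K$ large and integrate in time, to find
\[
\int\mathcal I^2\le CM+C\int\Big(\sum_{|\alpha|=m}\|w\|^2_{L^2(\Omega_R)}+\Oo^2+\E N\Big).
\]
Apply Lemma \ref{L10} at points $t_0\in[t_1+T_0,t_2-T_0]$ spaced at unit distance. The intervals $\mathcal J$ have bounded overlap. The times which are not covered have total length at most $2T_0$, and they contribute at most $CM$. With \eqref{equiv} we obtain
\[
\int N^2\le CM+C\gamma\int N^2+C_\gamma\int(\Oo^2+\E N).
\]
Fix $\gamma$ with $C\gamma\le\frac12$. Then use \eqref{s1}, and finally absorb $\int\E N$ by means of \eqref{small}. If $\omega$ is small enough, the result is
\begin{equation}\label{s2}
\sup_{[t_1,t_2]}N^2+\int_{t_1}^{t_2}N^2\le C_1N(t_1)^2+C_1(1+t_2-t_1)\varepsilon^2 .
\end{equation}
We now fix $\omega$.

\emph{Step 3: a uniform bound for $N$.} Let $M_*=\sup_{[0,T]}N^2$ and $T_1=2C_1^2$. For $t\le T_1$, \eqref{s2} gives $N(t)^2\le C\varepsilon^2$. For $t>T_1$, \eqref{s2} on $[t-T_1,t]$ provides a time $t'$ in that interval with
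\[
N(t')^2\le C_1M_*/T_1+C\varepsilon^2 .
\]
Then \eqref{s2} on $[t',t]$ gives $N(t)^2\le\frac12M_*+C\varepsilon^2$. Hence
\begin{equation}\label{s3}
N(t)\le C\varepsilon\qquad\text{on }[0,T].
\end{equation}

\emph{Step 4: outgoing waves.} Let $\tau(x)=\int_0^x(b\ell)^{-1}$ be the Alfv\'en travel time. For $s\in\R$ put
\[
\psi=\operatorname{sech}(\tau(x)\pm t-s),\qquad\mu(t)=\sup_x\psi\,e^{-a|x|}\le Ce^{-c|s\mp t|}.
\]
The weight $f=\psi^2$ satisfies $f_t\mp b\ell f_x=0$ and $|f_x|\le Cf$. By \eqref{id} and \eqref{s3},
\[
\frac{d}{dt}\|\psi W^\pm\|^2\le C\varepsilon\mu\,\|\psi W^\pm\|+C\varepsilon^2\mu^2 .
\]
The time integrals of $\mu$ and $\mu^2$ are bounded uniformly in $s$, so $\|\psi W^\pm(t)\|\le C\varepsilon$. Given a time and a cell, we can choose $s$ so that $\psi\ge c$ on that cell. This bounds the derivatives of order $m$ of $(V,\beta)$ on every cell outside $\Omega_R$. With Lemma \ref{L7}, interpolation and \eqref{s3}, we get
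\begin{equation}\label{s4}
N(t)+[(V,\beta)(t)]_m\le C\varepsilon\qquad\text{on }[0,T].
\end{equation}
The same computation with $f=1$ gives $\|(V,\beta)(t)\|_m\le C\varepsilon(1+t)$.

\emph{Step 5: conclusion.} Choose $\varepsilon_0$ so small that \eqref{boot} holds strictly at $t=0$ and $C\varepsilon_0\le\omega/2$ in \eqref{s4}. By continuity, \eqref{boot} and \eqref{s4} hold on all of $[0,T^*)$. Also $\|\rho-\rho_0\|_m\le CN\le C\varepsilon$, by \eqref{far}. Thus the $H^3$ norm of the perturbation is bounded on bounded time intervals, and $T^*=\infty$ by Lemma \ref{L6}. The stated estimate follows from \eqref{s4} and Lemma \ref{L7}.
\end{proof}

\section{Nonlinear instability}

We compare the solution with a growing linear solution, following the scheme of \cite{GS,G,HG,H}. One term of the approximation is enough here.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $U^1=(V^1,\beta^1,\eta^1)$, with pressure $q^1$, be the solution from Lemma \ref{L4}, and fix $\nu\in(\Lambda,\frac{13}{12}\lambda)$. Let $U=(V,\beta,\eta)$ be the nonlinear solution with data $(\delta\varphi,0,0)$, so that $\rho=\rho_0(x-\eta)$. Put
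\[
U^d=U-\delta U^1,\qquad q^d=q-\delta q^1,\qquad\Theta(t)=\delta e^{\lambda t}.
\]
Suppose that $\|U^d\|_3\le\Theta\le\Theta_0$ on $[0,T]$, where $\Theta_0$ is small. Then $\|U\|_3+\|\rho-\rho_0\|_3\le C\Theta$. In Case II this also ensures that $\rho=\rho_0$ for $|x|<r_0$. Subtracting \eqref{lin}, we find that
\begin{gather*}
\rho D_tV^d-D_B\beta^d+Q\eta^de_1+\nabla q^d,\qquad D_t\beta^d-D_BV^d,\\
D_t\eta^d-V_1^d,\qquad D_B\eta^d-\beta_1^d
\end{gather*}
are all $O(\Theta^2)$ in $H^3$. No derivative is lost, because in the remainders derivatives fall only on $U^1$.

Define $v,h,w,\pi$ from $(U^d,q^d)$ by \eqref{vhw}, for $\alpha=0$ and for $|\alpha|=3$. Put $E=\Theta^2$ in the first case and $E=\|U^d\|_2+\Theta^2$ in the second. We repeat the computation of Lemma \ref{L8} without weights, bounding every quadratic term by $C\Theta^2$. It gives \eqref{top1} and \eqref{top2} in all of $\Omega$, with $\|G_j\|\le CE$. If $\alpha=0$, then $\dv v=0$. If $|\alpha|=3$, then $\|\pi\|\le CE$ and $\|\dv v\|\le C\Theta$, and moreover $\|w\|\le CE$ when $\alpha_1\ge1$.

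Let
\[
\mathcal G=\int_\Omega\rho|v|^2+|h|^2+(Q+2\nu^2\rho)w^2 .
\]
By \eqref{coer2} if $\alpha_1=0$, and by the bound for $w$ otherwise,
\[
\mathcal G\ge\int_\Omega\rho(|v|^2+\nu^2w^2)+c\|h\|^2-C\Theta E .
\]
The equations therefore give
\[
\mathcal G'\le4\nu^2\int_\Omega\rho wv_1+C\Theta E\le2\nu\mathcal G+C\Theta E,\qquad\mathcal G(0)=0 .
\]
For $\alpha=0$, since $2\nu<3\lambda$, we obtain $\|U^d\|\le C\Theta^{3/2}$. Interpolation gives $\|U^d\|_2\le C\Theta^{7/6}$. For $|\alpha|=3$ we then have $\Theta E\le C\Theta^{13/6}$. Since $2\nu<\frac{13}6\lambda$, it follows that
\[
\|U^d\|_3\le C\Theta^{13/12}\le\Theta/2
\]
if $\Theta_0$ is small, independently of $\delta$. By continuity and Lemma \ref{L6}, the solution is smooth and satisfies these bounds up to $T^\delta=\lambda^{-1}\ln(\Theta_0/\delta)$. Decreasing $\Theta_0$ if necessary, we conclude that
\[
\|V(T^\delta)\|\ge c\,\Theta_0-C\Theta_0^{3/2}\ge\tfrac c2\Theta_0=:\varepsilon_1 .\qedhere
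\]
\end{proof}

\end{document}
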